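# Exponential mixing does not imply exponential mixing of order three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite $r$ we construct a volume-preserving $C^r$ diffeomorphism of a closed 8-manifold which is exponentially mixing, but whose triple correlations do not decay exponentially for generic smooth observables. This answers a question of Dolgopyat, Kanigowski and Rodriguez Hertz, the quantitative form of Rokhlin's multiple mixing problem.

## 1. Introduction

Let $F$ be a diffeomorphism of a compact manifold preserving a smooth probability measure. It is *exponentially mixing of order $k$* if there are $C,\eta>0$ and $d$ such that, for all $n_1<\dots<n_k$ and all smooth $u_1,\dots,u_k$,
$$\Big|\int\prod_j u_j\circ F^{n_j}-\prod_j\int u_j\Big|\le Ce^{-\eta\min_j(n_{j+1}-n_j)}\prod_j\|u_j\|_{C^d}.$$
Order two is called *exponential mixing*.

**Previous results.** Björklund, Einsiedler and Gorodnik [BEG] showed that, for actions of semisimple groups, the estimate of order two implies the estimates of all orders. Dolgopyat [D] obtained all orders for partially hyperbolic maps whose unstable leaves equidistribute exponentially fast. Dolgopyat, Kanigowski and Rodriguez Hertz [DKR] proved that every exponentially mixing $C^{1+\alpha}$ diffeomorphism preserving a smooth measure is Bernoulli. It is therefore mixing of all orders, but their proof gives no rate. A recent preprint [O] answers Rokhlin's qualitative problem by showing that every mixing transformation is mixing of all orders. For $\mathbb Z^2$-actions that statement is false [L].

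The quantitative problem is: *does exponential mixing imply exponential mixing of all orders?* This is Question 1.5 of [DKR] and Problem 5.2 of [DDKN], and it is called "a main open question" in [BD]. We show that the answer is no.

Let $X=\mathbb R^2/\mathbb Z^2$, $T=\begin{pmatrix}2&1\\1&1\end{pmatrix}$ and $G=\mathrm{SL}_2(\mathbb R)\times\mathrm{SL}_2(\mathbb R)$. Let $Y=G/\Gamma$, where $\Gamma$ is the cocompact lattice defined in §2. A $C^r$ map $B:X\to G$, called a *cocycle*, defines a volume-preserving $C^r$ diffeomorphism of $X\times Y$,
$$F_B(x,y)=(Tx,B(x)y).$$

**Theorem.** *For every integer $r\ge1$ there are a $C^r$ cocycle $B$ and an integer $K\ge100$ such that $F=F_B$ has the following properties.*

1. *There are $C,\eta>0$ such that for all $u,v\in C^1(X\times Y)$ and $n\ge0$,*
$$\Big|\int u\cdot v\circ F^n-\int u\int v\Big|\le Ce^{-\eta n}\|u\|_{C^1}\|v\|_{C^1}.$$
2. *For a residual set of triples $(u_0,u_1,u_2)\in C^\infty(X\times Y)^3$,*
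$$\limsup_{N\to\infty}\frac1N\log\Big|\int u_0\cdot u_1\circ F^{18N}\cdot u_2\circ F^{K^3N}-\prod_j\int u_j\Big|=0.$$
*In particular, $F$ is not exponentially mixing of order three.*
3. *Each component of $B$ is an $\mathrm{SL}_2(\mathbb R)$-cocycle with positive Lyapunov exponent, for which exponential large deviations fail.*

Part 3 is a by-product. Gouëzel and Stoyanov [GS, Appendix A] gave a continuous cocycle with this property and expected that Hölder examples exist. Our method does not reach $C^\infty$, and it does not decide whether exponential mixing implies the central limit theorem.

**Idea of the proof.** The products of a diagonal cocycle with positive drift move along a line in the diagonal subgroup of $G$. A tiny perturbation near the fixed point of $T$ can reverse the motion in either factor. The idea of exchanging Oseledets directions by a small Hölder perturbation is due to Bocker and Viana [BV], following Mañé and Bochi.

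With eight reversals, the path closes up after time $18N$ on a set of measure $e^{-o(N)}$. The loop has no other self-intersections. We arrange that the product around it is a prescribed element $P(T^{K^3N}x)$. The average of $P$ almost annihilates smooth mean-zero functions on $Y$, so pair correlations do not detect the loop. A third observation, at time $K^3N$, does. The perturbed cocycle is again smoothly conjugate to a diagonal one, so we can repeat the construction in the manner of Anosov and Katok [AK].

## 2. The base and the fibre

Intervals of times are intervals of integers. For $J=[s,t)$ write
$$f_J(x)=\sum_{j\in J}f(T^jx),\qquad B_J(x)=B(T^{t-1}x)\cdots B(T^sx).$$
For $g\in G$, let $\|g\|=\|g^{-1}\|$ be the larger of the operator norms of its two components. Put
$$a(h)=\begin{pmatrix}e^h&0\\0&e^{-h}\end{pmatrix},\quad U^+(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad U^-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$
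For a pair $h=(h^1,h^2)$ we write $a(h)=(a(h^1),a(h^2))\in G$.

Let $\lambda=(3+\sqrt5)/2<e$, and let $|E|$ denote Lebesgue measure on $X$. We use three standard facts about $T$.

* **(T1)** Correlations of $C^1$ functions are $O(\lambda^{-n})$. By smoothing, $|S\cap T^{-n}S'|=|S||S'|+O(\lambda^{-n/3})$ for squares $S,S'$.
* **(T2)** Birkhoff sums of a smooth function satisfy exponential large deviation bounds.
* **(T3)** A Markov partition codes Lebesgue measure as a mixing Markov chain. Cylinders of length $n$ have measure $\asymp\lambda^{-n}$. Two orbits with the same symbols on $[s,t]$ are $O(\lambda^{-\min(j-s,t-j)})$-close at each time $j\in[s,t]$.

Let $D$ be the quaternion algebra over $\mathbb Q(\sqrt5)$ ramified exactly at the primes $(2)$ and $(\sqrt5)$, which have norms 4 and 5. Let $\Gamma\subset G$ be generated by the norm-one units of a maximal order of $D$ and the centre of $G$. This is an irreducible cocompact lattice, and the centre of $G$ acts trivially on $Y$.

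Write $gf(y)=f(g^{-1}y)$. The action on $Y$ has strong spectral gap (see [KS], [BEG, §1.1]). Hence there is $\delta\in(0,1]$ such that
$$|\langle gf,f'\rangle|\le C\|g\|^{-\delta}\|f\|_{C^1}\|f'\|_{C^1}\qquad\text{whenever }\textstyle\int_Yf=0.\tag{1}$$
The $C^1$ form follows from the usual Sobolev form by smoothing.

This particular lattice is chosen for the following property.

**Lemma 1.** *Every nonconstant joint eigenfunction of the two Laplacians on $\mathrm{SO}(2)^2\backslash Y$ has at least one of its two eigenvalues greater than $1/4$.*

*Proof.* We use the positivity method of Stark and Odlyzko, applied to Rankin–Selberg functions as in [M].

The field has narrow class number one, and its totally positive units are squares. By strong approximation, the eigenvalues are therefore those of an infinite-dimensional automorphic representation of $D^\times$ with trivial central character and a vector fixed by the finite adelic units of the order. Its Jacquet–Langlands transfer $\Pi$ is cuspidal [JL]. It is an unramified twist of the Steinberg representation at the two ramified primes, and is unramified at all other primes.

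Suppose the eigenvalues are $\frac14-\nu_i^2$ with $\nu_1,\nu_2\in[0,\frac12)$. The function $L(s)=L(s,\Pi\times\tilde\Pi)$ has conductor and gamma factor
$$q=5^4(4\cdot5)^2=250000,\qquad L_\infty(s)=\prod_{i=1}^2\Gamma_{\mathbb R}(s)^2\,\Gamma_{\mathbb R}(s+2\nu_i)\,\Gamma_{\mathbb R}(s-2\nu_i).$$
By Rankin–Selberg theory ([J], [IK, Ch. 5]), $L'/L(s)\le0$ for $s>1$. Moreover, $\xi(s)=s(s-1)q^{s/2}L_\infty(s)L(s)$ is entire of order one, satisfies $\xi(s)=\xi(1-s)$, and has its zeros $\rho$ in $0\le\Re\rho\le1$. The Hadamard product gives
$$\frac{\xi'}{\xi}(3/2)=\sum_\rho\Re\frac1{3/2-\rho}\ge0.$$
The digamma function $\Psi$ is concave on $(0,\infty)$, and $\Psi(3/4)=-1.08586\ldots$. Therefore
$$\log q\ge8\big(\log\pi-\Psi(3/4)\big)-\tfrac{16}3>12.5.$$
But $\log250000<12.43$. ∎

Fix a real nonconstant joint eigenfunction $\varphi$ with $\|\varphi\|_2=1$, and put $\zeta(g)=\langle g\varphi,\varphi\rangle$.

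**Lemma 2.** *Let $K\ge100$ and $0<\varepsilon<1$. For all large $N$ there is a map $P:X\to G$, constant on the cells of the square grid of mesh $1/Z$, where $Z=2\lceil e^{K^2N}\rceil$, with the following properties.*

* **(P1)** *$\|P\|\le e^N$. All entries of both components have modulus at least $e^{-2N}$, and the upper left entries are positive.*
* **(P2)** *If $\int_Yf=0$, then, with $C$ depending only on $Y$,*
$$\Big|\int_X\langle P(x)f,f'\rangle\,dx\Big|\le C\big(e^{-N}\|f\|_2+e^{-5KN}\|f\|_{C^1}\big)\|f'\|_2.$$
* **(P3)** *$\int_X\zeta(P(x))\sin(2\pi x_1)\,dx\ge e^{-\varepsilon N}$.*

*Proof.* A bi-$\mathrm{SO}(2)^2$-invariant probability measure on $G$ acts on each joint eigenfunction by a scalar of modulus at most 1. It annihilates the orthogonal complement of these functions. Choose such a measure $\kappa$ with smooth density, supported in $\{\|g\|\le e\}$, whose scalar on $\varphi$ is at least $1/e$.

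The operator of $\kappa$ on $L^2(Y)$ is compact. So only finitely many members of an orthonormal basis of nonconstant joint eigenfunctions have a scalar of modulus greater than $e^{-3/\varepsilon}$. We take the basis to contain $\varphi$, which is then one of them. By Lemma 1, each has an eigenvalue greater than $1/4$ in one factor. The corresponding spherical function of the hyperbolic plane oscillates and has a zero. Hence an average over circles of suitable radius in that factor annihilates the eigenfunction.

Let $\kappa_0$ be the convolution of $\kappa$ with these finitely many circle averages. Put $\nu=\kappa_0*\kappa^{*q}$, where $q=\lceil\varepsilon N/3\rceil$. Then $\nu$ has operator norm at most $e^{-N}$ on $L^2_0(Y)$, and for large $N$ it is supported in $\{\|g\|\le e^N\}$. Also $\int\zeta\,d\nu=0$, and Jensen's inequality gives
$$\int\zeta^2\,d\nu\ge e^{-2q}\int\zeta^2\,d\kappa_0.$$
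The last integral is positive, since $\zeta$ is real-analytic and $\kappa_0$ has a density. The measures $\nu_\pm=(1\pm\zeta)\nu$ are probability measures with average $\nu$, and $\int\zeta\,d\nu_\pm=\pm\int\zeta^2d\nu$.

Under $\nu$, each matrix row has length at least $e^{-N}$ and a uniformly distributed direction. So the set where some entry has modulus below $e^{-2N}$ has mass $O(e^{-N})$. Remove this set from $\nu_\pm$ and renormalize.

Divide the remaining support into at most $e^{60KN}$ pieces, using cubes of side $e^{-7KN}$ in $\mathbb R^8$. Move the mass of each piece to one of its points. This changes $gf$ by $O(e^{-6KN}\|f\|_{C^1})$ in $L^2$. Round the masses to multiples of $1/Z$, at a cost of $O(e^{-N})$ in total variation. Multiply by central elements to make the upper left entries positive.

Finally, choose $P$ to depend only on $x_2$ in each of the halves $x_1<1/2$ and $x_1\ge1/2$, with the discretized laws $\nu_+$ and $\nu_-$ respectively. Then (P1) and (P2) hold. The integral in (P3) equals $\frac2\pi\int\zeta^2d\nu+O(e^{-N})$, which exceeds $e^{-\varepsilon N}$ for large $N$. ∎

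## 3. Reduction to one perturbation

Let $\Delta_n(B)$ be the supremum of $|\int u\cdot v\circ F_B^n|$ over all $u,v$ of $C^1$ norm at most 1 that have mean zero on every fibre $\{x\}\times Y$. For fixed $n$, it is continuous in $B$ in the $C^0$ topology.

Cocycles $B,B'$ are *conjugate* if $B'(x)=\Phi(Tx)B(x)\Phi(x)^{-1}$ for some $C^\infty$ map $\Phi:X\to G$. The map $(x,y)\mapsto(x,\Phi(x)y)$ then conjugates $F_B$ to $F_{B'}$, so $\Delta_n(B')\le C_\Phi\Delta_n(B)$.

Given $K$, put
$$\Lambda=K^5,\qquad\tau_*(x)=\Lambda\big(\tfrac12-2\cos2\pi x_1\big).$$
Call $\tau=(\tau^1,\tau^2)\in C^\infty(X,\mathbb R^2)$ *admissible* if, for $i=1,2$,
$$\tau^i>\tau_*,\qquad\tau^i(0)=-\Lambda,\qquad\Big|\int\tau^i-\Lambda\Big|<1.$$
For example, $\tau^1=\tau^2=\tau_*+\Lambda/2$ is admissible.

**Proposition 3.** *Given $r$, there are $K\ge100$ and $c\in(0,1)$ with the following property. For every admissible $\tau$ and every $0<\varepsilon<c/4$, there are $C^\infty$ cocycles $B=B^{(m)}$ and integers $N=N(m)\to\infty$ such that, for all large $m$:*

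* **(a)** *$B^{(m)}\to a(\tau)$ in $C^r$.*
* **(b)** *$B$ is conjugate to $a(\tau')$ for some admissible $\tau'$.*
* **(c)** *$\Delta_n(B)\le Ce^{-cn}$ for all $n$.*
* **(d)** *There are smooth $u_0,u_1,u_2$ with $\int u_2=0$ and $\|u_j\|_{C^k}\le C_ke^{k\varepsilon N}$ for all $k$, such that*
$$\int u_0\cdot u_1\circ F_B^{18N}\cdot u_2\circ F_B^{K^3N}\ge e^{-3\varepsilon N}.$$
* **(e)** *$|\{x:\|B_{[0,18N)}(x)\|\le e^N\}|\ge e^{-3\varepsilon N}$.*

*The constants $C$ and $C_k$ do not depend on $m$.*

*Proof of the Theorem.* Put $S(B)=\sup_ne^{cn/2}\Delta_n(B)$. Let $B_0=a(\tau)$ with $\tau$ admissible. By (a) and (c), $S(B_0)<\infty$.

Suppose $B_{j-1}$ is conjugate to an admissible diagonal cocycle. Apply the Proposition with $\varepsilon=c/(5j^2)$ and conjugate back. The resulting cocycles converge to $B_{j-1}$ in $C^r$, and they satisfy $\Delta_n\le C'e^{-cn}$ with $C'$ independent of $m$. Since each $\Delta_n$ is continuous, the upper limit of their values of $S$ is at most $S(B_{j-1})$.

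Taking $m$ large, we obtain a cocycle $B_j$, an integer $N_j>N_{j-1}$ and functions $u_{0,j},u_{1,j},u_{2,j}$ with
$$S(B_j)\le S(B_{j-1})+2^{-j},\qquad\int u_{2,j}=0,\qquad\prod_i\|u_{i,j}\|_{C^j}\le e^{N_j/j},$$
and such that $B=B_j$ satisfies
$$\int u_{0,j}\cdot u_{1,j}\circ F_B^{18N_j}\cdot u_{2,j}\circ F_B^{K^3N_j}>e^{-N_j/j},\qquad\big|\{\|B_{[0,18N_j)}\|<e^{2N_j}\}\big|>e^{-N_j/j}.\tag{2}$$
Conditions (2) are $C^0$-open in $B$. By making the successive perturbations small enough, we get a $C^r$ limit $B$ which satisfies (2) for every $j$ and has $S(B)<\infty$.

Split each observable into its fibre average and a remainder. The cross terms in a correlation vanish, so (T1) and $S(B)<\infty$ give part 1.

Let $\mathcal T_j$ be the trilinear form inside the absolute value in part 2, with $N=N_j$. For an integer $p\ge1$, the set of triples with $|\mathcal T_j|\le pe^{-N_j/p}$ for all $j$ is closed. If it had an interior point, trilinearity would give
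$$|\mathcal T_j(u_0,u_1,u_2)|\le Ce^{-N_j/p}\prod_i\|u_i\|_{C^k}$$
for some $C,k$ and all triples. This contradicts (2) for large $j$. Baire's theorem gives part 2.

Each component of $B_j$ has Lyapunov exponent greater than $\Lambda-1$. By upper semicontinuity, each component of $B$ has exponent at least $\Lambda-1$. The second inequality in (2) now gives part 3. ∎

The rest of the paper proves Proposition 3.

## 4. The perturbation

Constants in $O(\cdot)$ depend only on $r$ and $Y$. We take $K$ large compared with these constants. Given $\tau$ and $\varepsilon$, fix an integer $L\ge\Lambda+18/\varepsilon$ and put
$$\ell=Lm,\qquad N=2K\ell.$$
Then $\Lambda m\le\ell$ and $18m\le\varepsilon N$. All statements are for $m$ large in terms of $K,\tau,\varepsilon$. Constants $C_\tau$ may depend on these data, but not on $m$. We often work in one factor of $G$ and drop its index. Let $P$ be the map given by Lemma 2.

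### 4.1. Marks and cutoffs

Put
$$\mathcal K^1=\{1,3,5,12\},\qquad\mathcal K^2=\{6,13,15,17\},\qquad\mathcal K=\{0\}\cup\mathcal K^1\cup\mathcal K^2.$$
Choose closed discs $D_k\subset\mathbb R^2$, for $k\in\mathcal K$, within distance $1/10$ of the origin, such that all the sets $T^tD_k$ are pairwise disjoint in $\mathbb R^2$. Small discs centred on distinct invariant hyperbolas will do. Let $Q_k=\lambda^{-m}D_k\subset X$. A time $t$ is a *mark of type $k$* for $x$ if $T^tx\in Q_k$.

If $z\in Q_k$, then $T^tz$ is within $\lambda^{|t|-m}/10$ of $0$ for $|t|\le m$. So $z$ has no other mark in $[-m,m]$, and
$$\big|\tau_J(z)+\Lambda|J|\big|\le C_\tau\le m\qquad(J\subset[-m,m]).\tag{3}$$

Call an interval *$\rho$-regular* for $z$ if $\big|f_J(z)-|J|\int f\big|\le\rho m$ for all its subintervals $J$ and all $f\in\{\tau^1,\tau^2,\tau_*\}$. *Regular* means 1-regular. By (3), a regular interval of length at least $2m$ contains no mark, even at an endpoint.

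We define two kinds of sets, each with a *window* of times.

* For $Km\le n\le\ell$, let $\Omega_n$ consist of the $z\in\bigcup_{k\ne0}Q_k$ for which $[-Kn,-m)$ and $[m,Kn)$ are regular. Its window is $[-Kn,Kn)$.
* Let $W(\rho)$ have window $[-K^2N,K^2N)$ and consist of the $z$ with two properties. First, for every $k\in\mathcal K$, the point $T^{kN}z$ lies in the disc $Q_k$ shrunk concentrically by the factor $\rho$. Second, the ten intervals left in the window after removing all $[kN-m,kN+m)$ are $\rho$-regular.

A point of $\Omega_n$ or $W(1)$ has only the prescribed marks in its closed window. For every interval $J$ in the window,
$$\big|\tau_J-\Lambda|J|\big|\le|J|+40\Lambda m.\tag{4}$$

**Lemma 4.** $|W(1/4)|\ge e^{-18m}$.

*Proof.* Use (T3), and let $g$ be a large constant. Each of the nine disc conditions follows from a cylinder condition on $[kN-m-g,kN+m+g]$, which has measure $\asymp\lambda^{-2m}$.

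Shorten each of the ten other intervals by $3g$ at both ends. Their lengths are at most a fixed multiple of $m$. By the ergodic theorem, each is $\frac18$-regular with probability tending to one. Restoring its ends, or moving the point within a cylinder over the shortened interval, changes all the sums by at most $C_\tau$.

We thus have nineteen events, depending on blocks of symbols separated by at least $g$, whose intersection lies in $W(1/4)$. For a mixing Markov chain, the measure of the intersection is at least a constant times the product of the measures. So $|W(1/4)|\gg\lambda^{-18m}$. ∎

Let $A$ be the union of the closed squares of the grid of mesh $1/\lceil e^{2K^2N}\rceil$ that meet $W(1/4)$. Since $\|T^{\pm1}\|<e$, we have $A\subset W(1/2)$. For the same reason, the $e^{-2Kn}$-neighbourhood of $T^{kN}A$ lies in $\Omega_n$ for $k\ne0$.

By mollification we choose smooth functions with values in $[0,1]$ as follows.

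* The function $\chi_n$ is supported in $\Omega_n$, equals 1 on $\bigcup_{k\ne0}T^{kN}A$, and has $\|\chi_n\|_{C^r}\le e^{3rKn}$.
* The functions $\theta_1,\theta_2,\theta_3$ are supported in the interior of $A$, with $\theta_j=1$ on $\operatorname{supp}\theta_{j+1}$. On $A$ they equal 1 outside the $e^{-3K^2N}$-neighbourhood of the grid lines. Their $C^r$ norms are at most $e^{4rK^2N}$.
* The function $\vartheta$ vanishes near the grid lines of $P$, equals 1 outside their $e^{-3K^2N}$-neighbourhood, and has $C^r$ norm at most $e^{4rK^2N}$.

Put $\psi=\theta_3\cdot(\vartheta\circ T^{K^3N})$ and $A'=\{\psi=1\}$. Then
$$\|\psi\|_{C^r}\le e^{2rK^3N},\qquad|A|\ge e^{-\varepsilon N},\qquad|A\setminus A'|\le e^{-N}.\tag{5}$$

### 4.2. Insertions

In each factor, the new cocycle has the form $B=a(\tau)U^+(\beta^+)U^-(\beta^-)$. We start from $\beta^\pm=0$. Let $h_t(z)$, for $t\in\mathbb Z$, be defined by $h_0=0$ and $h_{t+1}-h_t=\tau(T^tz)$.

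To *insert $U^\pm(f(z))$ at time $t$* means to add $(e^{\pm2h_t}f)\circ T^{-t}$ to $\beta^\pm$. Note that $a(h)U^\pm(f)a(-h)=U^\pm(e^{\pm2h}f)$. So if all insertions affecting $[s,t)$ come from $z$, then
$$B_{[s,t)}(z)=a(h_t)\,V\,a(-h_s),\tag{6}$$
where $V$ is the product of the matrices inserted in $[s,t)$, with later ones on the left.

We will insert $U^+$ only at time $m$ or at times $\le-Km$. We will insert $U^-$ only at time $-m$ or at times $\ge Km$. These times always lie in the relevant window. By (3) and (4), $e^{\pm2h_t}\le e^{-\Lambda|t|}$ on the support of $f$. The chain rule shows that the *cost* of the insertion, meaning the $C^r$ norm of the function added to $\beta^\pm$, is at most
$$C_\tau e^{(2r-\Lambda)|t|}\|f\|_{C^r}.\tag{7}$$

### 4.3. Step 1: approximate reversals

Give the elements of each $\mathcal K^i$, in increasing order, the signs $\sigma_k=-,+,-,+$. Put $\alpha_n=e^{-K^4n}$ for $Km\le n\le\ell$, and put $\alpha_{Km-1}=1$ and $\alpha=\alpha_\ell$.

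Let $k\in\mathcal K^i$ and $\sigma=\sigma_k$. On $Q_k$ define
$$\gamma=\sigma\chi_{Km},\qquad b_n=-\sigma\sum_{j=Km}^n(\alpha_{j-1}-\alpha_j)\chi_j,\qquad D_n=1+b_n\gamma\in[\alpha_n,1].$$
In factor $i$, insert $U^-(\gamma)$ at time $-m$ and $U^+(b_\ell)$ at time $m$. For $Km\le n\le\ell$, also insert
$$U^+\Big(\frac{b_{n-1}}{D_{n-1}}-\frac{b_n}{D_n}\Big)\text{ at time }-n,\qquad U^-\Big(\frac{\gamma}{D_{n-1}}-\frac{\gamma}{D_n}\Big)\text{ at time }n.$$
For $n=Km$ the first fraction in each is omitted. The insertions at $\pm n$ are supported in $\operatorname{supp}\chi_n$. The sums telescope, and the total inserted product is
$$U^-(-\gamma/D_\ell)\,U^+(b_\ell)\,U^-(\gamma)\,U^+(-b_\ell/D_\ell)=a(\log D_\ell).\tag{8}$$

The $C^r$ norms of $\gamma$ and $b_n$ are at most $e^{O(K^2m)}$. Those of $\gamma/D_n$ and $b_n/D_n$ are at most $e^{O(K^4n)}$. Since $\Lambda=K^5$, (7) shows that the total cost tends to zero as $m\to\infty$.

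### 4.4. Step 2: closing the loop

Let $z\in A$, and fix a factor $i$. Call a time *reversed* if it lies between the first and second, or between the third and fourth, of the times $kN$ with $k\in\mathcal K^i$. Left endpoints are included and right endpoints are not. Define $H_t(z)$ like $h_t(z)$, but with $\tau$ replaced by $-\tau$ at reversed times.

Let $\omega^i:\mathbb R\to\mathbb R$ be continuous, with $\omega^i(0)=0$, initial slope $+1$, and slope changing sign exactly at the points of $\mathcal K^i$. Its values at these points are $1,-1,1,-6$ for $i=1$, and $6,-1,1,-1$ for $i=2$. In both cases $\omega^i(18)=0$. By (4),
$$|H_t-\Lambda N\omega^i(t/N)|\le|t|+N.\tag{9}$$
In particular $|H_{18N}|\le19N$. For $k\in\mathcal K^i$, the number $H_{kN}$ has sign $-\sigma_k$ and modulus at least $\Lambda N/2$.

Let $\tilde P=a(-H_{18N})P^i(T^{K^3N}z)$. Its entries have modulus between $e^{-21N}$ and $e^{21N}$. Define $p_k$, for $k\in\mathcal K^i$ in increasing order, to be
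$$\frac{\tilde P_{11}-1}{\tilde P_{12}},\qquad\tilde P_{12},\qquad\frac{\tilde P_{22}-1}{\tilde P_{12}},\qquad0.$$
The ordered product of the matrices $U^{\sigma_k}(p_k)$ is then $\tilde P$. Put
$$d_k=(1-\theta_2)\alpha+\psi\,p_k\,e^{-2|H_{kN}|}.$$
This is smooth in the interior of $A$, because $\psi$ vanishes near the discontinuities of $p_k$.

For $k\in\mathcal K^i$ and $\sigma=\sigma_k$, make three further insertions *relative to the point $T^{kN}z$*, with coefficients evaluated at $z$:
$$U^+(-\sigma\theta_1/\alpha)\text{ at }-\ell,\qquad U^+(\sigma(d_k-\alpha))\text{ at }m,\qquad U^-(\sigma\theta_1/\alpha)\text{ at }\ell.$$
All coefficients extend smoothly by zero. The first and last have $C^r$ norm at most $e^{O(K^4\ell)}$. The middle one has $C^r$ norm at most
$$e^{-K^4\ell+O(K^3\ell)}+e^{-\Lambda N+O(K^3N)}.$$
By (7), the cost tends to zero.

At $T^{kN}z$ all the $\chi_n$ equal 1. So $\gamma=\sigma$, $b_\ell=\sigma(\alpha-1)$ and $D_\ell=\alpha$ there. After Steps 1 and 2, the total product inserted at this mark is therefore
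$$V_k=U^-\big(-\sigma(1-\theta_1)/\alpha\big)\begin{pmatrix}d_k&-\sigma\\\sigma&0\end{pmatrix}U^+\big(\sigma(1-\theta_1)/\alpha\big).$$
Call $t\in[-KN,KN]$ *clear* if $|t-kN|>\ell$ for all $k\in\mathcal K^i$. By (6), the product $B_{[s,t)}(z)$ between clear times is the unperturbed product with $V_k$ placed at each time $kN$.

Suppose $\theta_1(z)=1$, and let $w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Then $V_k=w^{-1}U^-(d_k)$ if $\sigma_k=-$, and $V_k=U^+(d_k)w$ if $\sigma_k=+$. Since $wa(h)w^{-1}=a(-h)$, for clear $s<t$ we obtain
$$B_{[s,t)}(z)=w_t\,a(H_t)\Big(\prod_{k\in\mathcal K^i,\ s<kN<t}U^{\sigma_k}(q_k)\Big)a(-H_s)\,w_s^{-1},\qquad q_k=e^{2|H_{kN}|}d_k.\tag{10}$$
Here $w_t=w^{-1}$ at reversed times and $w_t=1$ otherwise. On $A'$ we have $q_k=p_k$. Taking both factors together,
$$B_{[0,18N)}(z)=P(T^{K^3N}z)\qquad(z\in A').\tag{11}$$

**Lemma 5.** *For every $z\in A$, the upper left entry of each component of $B_{[0,18N)}(z)$ is at least $e^{-40N}$.*

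*Proof.* By the nesting of the cutoffs, there are three cases.

If $\theta_2=0$, then $d_k=\alpha$ and
$$V_k=\begin{pmatrix}\alpha&-\sigma\theta_1\\\sigma\theta_1&(1-\theta_1^2)/\alpha\end{pmatrix}.$$
The sum of $\tau$ between consecutive marks of the factor is at least $\Lambda N$. Expanding the product, the entry is at least $e^{h_{18N}}(\alpha^4-7\alpha^{-4}e^{-2\Lambda N})$. This exceeds 1, because $\alpha=e^{-K^3N/2}$.

If $\theta_1=1$ and $\psi=0$, then all $q_k\ge0$. By (10), the entry is at least $e^{H_{18N}}$.

If $\theta_1=\theta_2=1$, then $q_k=\psi p_k$. By (10), the entry is
$$e^{H_{18N}}\big(1+\psi^2(\tilde P_{11}-1)\big)\ge e^{H_{18N}}\min(1,\tilde P_{11}).\qquad∎$$

### 4.5. Step 3: making the total product diagonal

On $A$ put $V=a(-h_{18N})B_{[0,18N)}$. By (4), $h_{18N}\le19\Lambda N$. The matrices $V_k$ have $C^r$ norm at most $e^{O(K^3N)}$. The product formula and Lemma 5 therefore give
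$$V_{11}\ge e^{-20\Lambda N},\qquad\|V\|_{C^r(\operatorname{int}A)}\le e^{40\Lambda N}.\tag{12}$$
Off the support of $\theta_1$, the matrix $V$ is diagonal.

In each factor, relative to $z\in A$, insert
$$U^+(-V_{12}/V_{11})\text{ at time }-KN,\qquad U^-(-V_{21}/V_{11})\text{ at time }KN.$$
The total inserted product relative to $z$ becomes $a(\log V_{11})$. The coefficients have $C^r$ norm at most $e^{O(\Lambda N)}$, while (7) supplies the factor $e^{(2r-\Lambda)KN}$. So the cost tends to zero.

This completes the definition of $B$ and proves **(a)**. Formula (11) is unchanged, and (10) remains valid for clear times with $-KN<s<t\le KN$. By (5), (11) and (P1), we also have **(e)**.

## 5. Blocks and the proof of (b)

Fix $x\in X$. We group the perturbed times along its orbit into *blocks* $I=[j-R,j+R]$.

* If $T^jx\in A$, there is a *large block* with centre $j$ and radius $R=KN$. It *owns* the marks $j+kN$ for $k\in\mathcal K$.
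* If $T^jx\in\operatorname{supp}\chi_n$ for some $n$, and no large block owns $j$, there is a *small block* with centre $j$. Its radius $R$ is the largest such $n$.

The *halo* of $I$ is $I^*=[j-KR/3,j+KR/3]$. Windows contain only their prescribed marks. So the centres of two blocks of radii $R,R'$ are more than $K\max(R,R')$ apart. Hence the halos are disjoint, and times outside all halos occur with bounded gaps. Outside the blocks, $B=a(\tau)$.

For each block and each factor we have:

* **(B1)** $B_I=a(\tau_I-\rho)$ with $|\rho|\le\Lambda R$.
* **(B2)** $(\tau-\tau_*)_{I^*}\ge2\Lambda R$.
* **(B3)** $\log\|B_J\|\le6\Lambda|J|+40\Lambda m$ for every interval $J\subset I^*$.

Property (B1) follows from (8) and (12). For (B2), recall that $\tau-\tau_*$ is positive and has mean greater than $\Lambda/2-1$, and note that $I^*$ contains a regular interval of length at least $KR/4$. For (B3), use (4) and the bound $\log\|B\|\le|\tau|+1\le\tau+4\Lambda$.

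We now diagonalize $B$, one factor at a time. Given $x$, choose a time $s\le0$ outside all blocks. Let $v_1(x),v_2(x)$ be the columns of $B_{[s,0)}(x)$, normalized to unit length. By (B1), they do not depend on $s$.

The condition that a given time lies outside all blocks is open in $x$, since $A$ and the sets $\operatorname{supp}\chi_n$ are closed. So $v_1$ and $v_2$ are smooth. Let $\Phi$ have columns $v_1$ and $v_2/\det(v_1,v_2)$. Then
$$\Phi(Tx)^{-1}B(x)\Phi(x)=a(\tilde\tau(x))$$
for a smooth function $\tilde\tau$. Moreover, $\Phi(x)=1$ when time 0 is outside all blocks. If the endpoints of $J$ are outside all blocks, it follows that $\tilde\tau_J=\tau_J-\sum\rho$, where the sum is over the blocks in $J$.

The fixed point has no marks, so $\tilde\tau(0)=-\Lambda$. By the ergodic theorem,
$$\Big|\int\tilde\tau-\int\tau\Big|\le\Lambda KN\sum_k|Q_k|\longrightarrow0\qquad(m\to\infty).$$
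If the endpoints of $J$ are outside all halos, then (B1) and (B2) give
$$(\tilde\tau-\tau_*)_J\ge\tfrac12(\tau-\tau_*)_J\ge\tfrac12|J|\min(\tau-\tau_*).$$
Hence $(\tilde\tau-\tau_*)_{[0,q)}>0$ everywhere for some large $q$. The function
$$\tau'=\tau_*+q^{-1}(\tilde\tau-\tau_*)_{[0,q)}$$
is smoothly cohomologous to $\tilde\tau$ and satisfies the three admissibility conditions. This proves **(b)**.

## 6. Growth away from the closing times

Call a pair $(s,t)$ *closing* if $|s|\le KN/\Lambda$ and $|t-18N|\le KN/\Lambda$. Let $E_n$ be the union of the sets $T^sA'$ over all $s$ for which $(s,s+n)$ is closing. This union is disjoint, since a point of $A$ has only one mark in $(-N,N)$.

**Lemma 6.** *There are $C,c_1>0$, independent of $\tau,\varepsilon$ and large $m$, such that for all $n\ge1$,*
$$\big|\{x\notin E_n:\ \log\|B_{[0,n)}(x)\|<n/K^2\}\big|\le Ce^{-c_1n}.$$

*Proof.* Put $J=[0,n)$. By (T2), $(\tau_*)_J\ge\Lambda n/4$ outside a set of exponentially small measure. We may therefore disregard all $x$ for which
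$$\log\|B_J(x)\|\ge(\tau_*)_J(x)-\Lambda n/8.\tag{13}$$

*Case 1: every block meeting $J$ has radius at most $4n/K$.* Remove from $J$ the at most two partial blocks at its ends. By (B3), this changes $\log\|B_J\|$ by $O(\Lambda n/K)$. The same bound holds for the change in $(\tau_*)_J$.

The remaining product is diagonal. By (B2), the loss $\rho$ of each block is paid for by $\tau-\tau_*$ on its halo. The only exceptions are the at most two blocks whose halos leave the remaining interval, and they cost $O(\Lambda n/K)$. So (13) holds.

In the remaining cases, $J$ meets a block of radius $R>4n/K$. Then $J$ lies in its halo and meets no other block.

*Case 2: the block is small.* One factor is unperturbed on $J$, so (13) holds.

*Case 3: the block is large.* Then $n<K^2N$. Measure time from the centre of the block, so that $x=T^sz$ with $z\in A$, and we must bound $B_{[s,t)}(z)$ with $t=s+n$.

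Suppose $n\le N/2$, or $t\le0$, or $s\ge18N$. Then in one factor the interval contains at most one insertion, and it comes from Step 3. That component has upper left entry $e^{\tau_{[s,t)}}$, so (13) holds.

We may thus assume that $n>N/2$, $t>0$ and $s<18N$. By (5), the points $x$ arising from $z\in A\setminus A'$ have total measure at most
$$2K^2Ne^{-N}\le e^{-n/(2K^2)}.$$
It remains to prove the following claim.

*If $z\in A'$ and $(s,t)$ is not closing, then $\log\|B_{[s,t)}(z)\|\ge N$.*

First suppose $s\le-KN$ or $t>KN$. If $[s,t)$ contains $[0,18N)$, the upper left entry of each component is $e^{\tau_{[s,t)}}V_{11}$. By (4) and (12), this is at least $e^{\Lambda KN/2-20\Lambda N}$.

Otherwise, split $[s,t)$ at $0$ or $18N$. The part outside $[0,18N)$ gives a triangular matrix of norm at least $e^{\Lambda KN/2}$. The part inside has norm at most $e^{O(\Lambda N)}$, by (B3). In both situations the claim follows.

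Now suppose $-KN<s<t\le KN$. In (10) we have $q_k=p_k$. The diagonal entries of the product in parentheses belong to $\{1,\tilde P_{11},\tilde P_{22}\}$. For clear $s,t$, each component therefore has logarithmic norm at least $|H_t-H_s|-21N$. Moving $s$ and $t$ to clear times costs $O(\Lambda\ell)$, by (B3). Using (9), we get
$$\log\|B_{[s,t)}(z)\|\ge\Lambda N\big(|\omega(t/N)-\omega(s/N)|_\infty-O(1/K)\big),\qquad\omega=(\omega^1,\omega^2).\tag{14}$$

View the curve $\omega$ in the coordinates $\big(\frac{\omega^1+\omega^2}2,\frac{\omega^2-\omega^1}2\big)$. It arrives from the left along the horizontal axis. It then follows the polygon
$$(1,0),\ (1,2),\ (3,2),\ (3,3),\ (-3,3),\ (-3,2),\ (-1,2),\ (-1,0),$$
which is the outline of a letter T, and leaves to the right along the axis. Thus $\omega(s')=\omega(t')$ with $s'<t'$ only when $|s'|\le1$ and $t'=s'+18$.

The two ends of the curve go in opposite directions. By compactness, $|\omega(t')-\omega(s')|_\infty$ is bounded below by an absolute positive constant for $t'-s'\ge1/2$, unless
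$$|s'|\le5/4\quad\text{and}\quad|t'-s'-18|\le1/4.\tag{15}$$
So (14) proves the claim unless $(s/N,t/N)$ satisfies (15).

In that case, use factor 1 if $s\le0$ and factor 2 if $s>0$. Then $s$ precedes, and $t$ follows, all insertions of Steps 1 and 2 in the chosen factor. In that factor, (10) becomes
$$B_{[s,t)}(z)=a(h_t-h_{18N})\,P(T^{K^3N}z)\,a(-h_s).\tag{16}$$
All four entries of $P$ have modulus at least $e^{-2N}$. Hence the logarithmic norm is at least $|h_s|+|h_t-h_{18N}|-2N$. Since $(s,t)$ is not closing, (4) shows that this is at least $KN/2-2N\ge N$. ∎

## 7. Pair and triple correlations

Put $c=\min(c_1,\delta/(2K^2))$.

Let $S$ be one of the grid squares forming $A$. Let $f$ be constant on the cells of the grid of $P$, with $|f|\le1$. There are at most $e^{3K^2N}$ cells, and $|S|\ge e^{-5K^2N}$. So (T1) gives
$$\int_Sf(T^{K^3N}z)\,dz=|S|\Big(\int_Xf+O(e^{-N})\Big).\tag{17}$$

**Proof of (c).** Let $u,v$ be as in the definition of $\Delta_n$, and write $u_x=u(x,\cdot)$. Then
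$$\int u\cdot v\circ F_B^n=\int_X\langle B_{[0,n)}(x)u_x,\ v_{T^nx}\rangle\,dx.$$
By (1) and Lemma 6, the complement of $E_n$ contributes at most $Ce^{-cn}$.

Fix a closing pair $(s,t)$ with $t-s=n$. For $z\in A'$, formula (16) holds in both factors. By (5), the contribution of $T^sA'$ is
$$\int_A\langle P(T^{K^3N}z)f_z,\ f'_z\rangle\,dz+O(e^{-N}),$$
where
$$f_z=a(-h_s)\,u_{T^sz},\qquad f'_z=a(h_{18N}-h_t)\,v_{T^tz}.$$
These functions have mean zero and $L^2$ norm at most 1. Since $|h_s|\le2KN$, we have $\|f_z\|_{C^1}=O(e^{4KN})$.

As $z$ varies in one square $S$ of $A$, the points $T^sz,T^tz$ and the numbers $h_s,h_t,h_{18N}$ vary by at most $C_\tau e^{19N-2K^2N}$. Thus $f_z$ and $f_z'$ vary by $O(e^{-N})$ in the uniform norm. Freeze them at the centre of $S$. By (17) and (P2), the integral over $S$ is $O(e^{-N}|S|)$.

For each $n$ there are at most $N$ closing pairs with $t-s=n$, and there are none unless $n\le19N$. So $E_n$ contributes $O(Ne^{-N})$, which is at most $Ce^{-cn}$ in this range. This proves **(c)**.

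**Proof of (d).** Choose a smooth $\eta:X\to[0,1]$, supported in $Q_0$ and equal to 1 on the concentric disc of half the radius, with $\|\eta\|_{C^k}\le C_ke^{km}$. Put
$$u_0(x,y)=\eta(x)\varphi(y),\qquad u_1(x,y)=\varphi(y),\qquad u_2(x,y)=\sin2\pi x_1.$$
These functions satisfy the required norm bounds, and $\int u_2=0$. Their triple correlation is
$$\int_X\eta(x)\,\zeta\big(B_{[0,18N)}(x)\big)\,u_2(T^{K^3N}x)\,dx.$$
By (1) and Lemma 6, the complement of $E_{18N}$ contributes at most $Ce^{-cN}$ in modulus.

Suppose $x=T^sz\in E_{18N}$ and $\eta(x)\ne0$. Then $s$ is a mark of $z$ with $|s|<N$, so $s=0$ and $x\in A'$. On $A'$ we have $\eta=1$, and (11) holds.

The function $u_2$ is constant on each cell of $P$ up to $O(e^{-N})$. By (5), (17) and (P3), the triple correlation is therefore at least
$$|A|\int_X\zeta(P(x))\sin(2\pi x_1)\,dx-Ce^{-cN}\ \ge\ e^{-2\varepsilon N}-Ce^{-cN}\ \ge\ e^{-3\varepsilon N},$$
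because $\varepsilon<c/4$. This proves **(d)**, and completes the proofs of Proposition 3 and the Theorem. ∎

## References

[AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[BD] F. Bianchi, T.-C. Dinh, *Every complex Hénon map is exponentially mixing of all orders and satisfies the CLT*, arXiv:2301.13535.

[BEG] M. Björklund, M. Einsiedler, A. Gorodnik, *Quantitative multiple mixing*, J. Eur. Math. Soc. 22 (2020).

[BV] C. Bocker-Neto, M. Viana, *Continuity of Lyapunov exponents for random two-dimensional matrices*, Ergodic Theory Dynam. Systems 37 (2017).

[D] D. Dolgopyat, *Limit theorems for partially hyperbolic systems*, Trans. Amer. Math. Soc. 356 (2004).

[DDKN] D. Dolgopyat, C. Dong, A. Kanigowski, P. Nándori, *Flexibility of statistical properties for smooth systems satisfying the central limit theorem*, Invent. Math. 230 (2022). Numbering follows arXiv:2006.02191.

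[DKR] D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, *Exponential mixing implies Bernoulli*, Ann. of Math. 199 (2024); arXiv:2106.03147.

[GS] S. Gouëzel, L. Stoyanov, *Quantitative Pesin theory for Anosov diffeomorphisms and flows*, arXiv:1610.05547.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[J] H. Jacquet, *Automorphic Forms on GL(2), Part II*, Lecture Notes in Math. 278, 1972.

[JL] H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[KS] D. Kelmer, P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,ℝ)*, J. Eur. Math. Soc. 11 (2009).

[L] F. Ledrappier, *Un champ markovien peut être d'entropie nulle et mélangeant*, C. R. Acad. Sci. Paris 287 (1978).

[M] S. D. Miller, *The highest lowest zero and other applications of positivity*, Duke Math. J. 112 (2002).

[O] OpenAI, *Rokhlin's multiple-mixing problem for one transformation*, preprint, September 2026, github.com/openai/math.
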